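# Topological entropy of three-dimensional Reeb flows is C⁰ lower semicontinuous

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that topological entropy is lower semicontinuous in the C⁰ topology at every smooth contact form on every closed contact 3-manifold. In particular, the entropy of the geodesic flow on a closed surface is C⁰ lower semicontinuous at every smooth metric. This settles two conjectures of Alves, Dahinden, Meiwes and Pirnapasov.

## 1. Introduction

Let $(Y,\xi)$ be a closed connected co-oriented contact 3-manifold. All forms and metrics are $C^\infty$. For contact forms defining $\xi$, put $d(\alpha,\alpha')=\max|\log(\alpha'/\alpha)|$. Let $h(\alpha)$ be the topological entropy of the Reeb flow. The distance $d$ gives no control over the Reeb vector field.

**Theorem A.** *For every contact form $\alpha_0$ and every $\varepsilon>0$ there is $\delta>0$ such that $d(\alpha,\alpha_0)<\delta$ implies $h(\alpha)>h(\alpha_0)-\varepsilon$.*

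Applying this to unit cotangent bundles gives:

**Corollary B.** *On any closed surface, the topological entropy of the geodesic flow is lower semicontinuous in the $C^0$ topology at every Riemannian or Finsler metric.*

In particular, a smooth contact form or metric that is a uniform limit of zero-entropy ones has zero entropy.

**Previous results.** Alves and Meiwes [AM] discovered braid stability and deduced that entropy is Hofer lower semicontinuous for Hamiltonian diffeomorphisms of surfaces. See [H3, AMS] for extensions. For geodesic flows, $C^0$-robustness of positive entropy and of links of closed geodesics is studied in [ADMM, AMa].

The best previous result on our problem is due to Alves, Dahinden, Meiwes and Pirnapasov [ADMP]. They prove lower semicontinuity at a $C^\infty$-open and dense set of contact forms, at right-handed forms on the tight $S^3$, and at nondegenerate Riemannian metrics on orientable surfaces. They conjecture Theorem A and the orientable Riemannian case of Corollary B; see also [AM2]. We remove all hypotheses on $\alpha_0$.

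**Method.** The key idea of [AM] is that finitely many hyperbolic orbits capture almost all of the entropy. Holomorphic cylinders of small energy carry these orbits through the perturbation, and positivity of intersections preserves their topology. We use this idea in the neck-stretching form of [ADMP].

For flows there is no Nielsen–Thurston theory to finish the argument, so orbits of arbitrarily large period $T$ must be carried along too. Their cylinders have energy of order $\delta T$, and holomorphic planes can break off. In [ADMP] the planes are blocked by the boundary of a Birkhoff section, which is not known to exist in general.

We block the planes with $U$-curves of embedded contact homology (ECH), whose action is bounded independently of $T$. Such curves were used for other purposes in [CHP, CDR]. When $\alpha_0$ is degenerate, their asymptotic orbits may be destroyed by the perturbation. The main new step (§5) overcomes this by stacking the perturbation on a cobordism that maximizes an invariant with finitely many values. A contact surgery (§3) makes this invariant well defined on every $Y$.

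## 2. Tools

An *orbit* is a closed Reeb orbit, possibly multiply covered. An *orbit set* is a finite sum of orbits. The action is denoted by $\mathcal A$.

### Dynamics

**(D1)** [M, Theorem 4]. If $0<\varepsilon<h(\alpha_0)$, there are a link $L$ of hyperbolic orbits and a horseshoe of entropy at least $h(\alpha_0)-\varepsilon$, each of whose orbits is the only orbit in its free homotopy class in $Y\setminus L$. Thus the set $\mathcal X$ of simple orbits of the horseshoe satisfies
$$\limsup_{T\to\infty}\tfrac1T\log\#\{x\in\mathcal X:\mathcal A(x)\le T\}\ge h(\alpha_0)-\varepsilon .$$

**(D2)** [AP]; see also [ADMP, §1]. Let $L'$ be a link of orbits of $\alpha$. Let $n_{L'}(T)$ count the free homotopy classes in $Y\setminus L'$ that contain an orbit of action at most $T$. Then $h(\alpha)\ge\limsup\frac1T\log n_{L'}(T)$.

**(D3)** [Y, N]. The function $h$ is upper semicontinuous in the $C^\infty$ topology.

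### Holomorphic curves

A curve *from $a$ to $b$* has positive ends at the orbit set $a$ and negative ends at $b$. In a symplectization with a cylindrical almost complex structure, its *area* $\mathcal A(a)-\mathcal A(b)$ is nonnegative. The area vanishes only for covers of trivial cylinders.

For genus zero curves we use SFT compactness [BEHWZ]. In Lemma 6.2 the almost complex structures agree outside a compact set, and on it they converge uniformly with bounded first derivatives. This suffices, since the local compactness theory requires only $C^0$ convergence [IS]. For curves without a genus bound we use compactness for broken holomorphic currents, including under neck stretching [H1, §5], [H2].

By exactness, a connected genus zero building with one positive end is a rooted tree, and each component has exactly one positive end. If a negative end is distinguished, we call the path leading to it the *trunk*.

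Trivialize $\xi$ along each simple nondegenerate orbit $\gamma$, and let $\rho_\gamma$ be the rotation number. An end of multiplicity $d$ at $\gamma$ is the graph of $d$ *branches* $z(s,t)\in\mathbb C$, each $d$-periodic in $t$. By [S], two distinct branches at a negative end satisfy
$$z-z'=e^{\nu s}\big(f(t)+o(1)\big),\qquad \nu>0.\tag{1}$$
Here $f$ is an eigenfunction of the asymptotic operator. It is a nowhere zero periodic solution of a linear ODE determined by $\nu$. Its mean winding number $w(z-z')$ is at least $\rho_\gamma$. For a given period and winding number there are at most two values of $\nu$ [HWZ]. At positive ends, $w\le\rho_\gamma$.

### An intersection pairing

Let $Q$ be the relative intersection number of [H1, §3], and let $m^\pm_\gamma(C)$ be the total multiplicity of the positive or negative ends of $C$ at $\gamma$. Define
$$C\bullet C'=Q(C,C')+\sum_\gamma\rho_\gamma\big(m_\gamma^+(C)\,m_\gamma^+(C')-m_\gamma^-(C)\,m_\gamma^-(C')\big).$$
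This pairing is bilinear, depends only on relative homology classes, and is additive over the levels of buildings.

By definition, $Q$ is the algebraic intersection number corrected by the linking numbers of the ends. Hence, for surfaces with holomorphic ends and no common branch,
$$C\bullet C'=\#(C\cap C')+\sum|w(z-z')-\rho_\gamma| .\tag{2}$$
The sum runs over pairs consisting of a branch of $C$ and a branch of $C'$ at the same orbit and the same end of the cobordism.

So distinct irreducible holomorphic curves pair nonnegatively, and positively if they meet. In a symplectization, self-pairings are also nonnegative: a trivial cylinder has self-pairing zero, and any other curve can be translated.

**Lemma 2.1.** *In a symplectization, let $D$ be a broken curve with no negative ends, and let $C$ be a broken curve from $b$ to $c$. Then*
$$D\bullet(\mathbb R\times b)\ge D\bullet(\mathbb R\times c)\ge0 .$$
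*The left side is positive if a translate of an irreducible component of $C$ meets a component of $D$ and has a different image.*

*Proof.* Insert trivial levels to align $D$ and $C$ in any way. The sum of the levelwise pairings is independent of the alignment, and all its terms are nonnegative. With $D$ above $C$, the sum is $D\bullet(\mathbb R\times b)$. With $D$ below $C$, it includes $D\bullet(\mathbb R\times c)$. For the last claim, put the two components in the same level. ∎

### ECH

We use $\mathbb Z/2$ coefficients. The following hold on any closed connected contact 3-manifold.

**(E1)** [T, CH, CHR]. There are $\Gamma\in H_1$ and nonzero classes $\sigma_k\in ECH(\Gamma)$ with $U\sigma_{k+1}=\sigma_k$. Their spectral invariants $c_k(\beta)$ are monotone and homogeneous in the contact form $\beta$, and $c_k(\beta)=O(\sqrt k)$.

**(E2)** [H1]. For nondegenerate $\beta$ and generic data, the chain map $U$ counts holomorphic currents through a point $(0,z)$.

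**(E3)** [HT, Theorem 1.9 and Corollary 5.8]. Consider an exact cobordism with a compatible almost complex structure that is cylindrical and generic on the ends. Its filtered ECH map is induced by a chain map whose coefficient from $a$ to $b$ vanishes unless there is a broken curve from $a$ to $b$. If the cobordism is homotopic to a piece of a symplectization, the induced map is the inclusion map, after rescaling.

**(E4)** [I]. For any contact form, the actions of orbit sets form a closed set of measure zero.

## 3. The reference data

We may assume $0<\varepsilon<h(\alpha_0)$. Take $L$ and $\mathcal X$ from (D1). Move finitely many orbits from $\mathcal X$ to $L$, so that the components $\gamma_i$ of $L$ span a subspace of $H_1(Y;\mathbb Q)$ containing the class of every $x\in\mathcal X$. The uniqueness and growth properties persist. Put $T_i=\mathcal A(\gamma_i)$.

### Surgery

Let $\mu_i$ and $l_i^0$ be meridians and longitudes on the boundary $\partial$ of a tubular neighbourhood of $L$. The kernel of $H_1(\partial;\mathbb Q)\to H_1(Y\setminus L;\mathbb Q)$ is Lagrangian. If it contains $\sum u_i(l_i^0+n\mu_i)$ and $\sum u_i'(l_i^0+n'\mu_i)$ with $n\ne n'$, then $\sum u_iu_i'=0$. So for all but finitely many $n$, the classes $l_i=l_i^0+n\mu_i$ span a complement of the kernel.

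Fix such an $n$, and let $Y'$ be the Dehn filling along the $l_i$. All of $H_1(\partial;\mathbb Q)$ dies in $Y'$. Therefore
$$[x]=0\ \text{ in }H_1(Y';\mathbb Q)\quad\text{for every }x\in\mathcal X.\tag{3}$$

By the neighbourhood theorem for transverse knots, $\xi$ has a contact form $\alpha_1$ that equals $\alpha_0$ along $L$ and is given near $\gamma_i$ by
$$\alpha_1=(T_i+\sqrt2\,p)\,dt+p\,d\theta .$$
Here $t,\theta\in\mathbb R/\mathbb Z$, $p=\pi r^2$, and the $t$-circles represent $l_i$. The Reeb field is $(\partial_t-\sqrt2\,\partial_\theta)/T_i$.

Use the same formula on $-T_i/\sqrt2\le p\le0$, and collapse the $t$-circles at $p=-T_i/\sqrt2$. With $q=T_i+\sqrt2p$ the form reads $q\,dt-(T_i-q)\,d\theta/\sqrt2$, so we obtain a smooth contact form $\alpha_1'$ on $Y'$. The only simple orbits in the added solid tori are their *cores*, which have action $T_i/\sqrt2$.

Any form $\beta$ on $Y$ that equals $\alpha_1$ near $L$ extends in the same way to a form $\beta'$ on $Y'$.

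### Constants

Fix $m>0$ smaller than every $T_i/\sqrt2$ and smaller than half the least action of an orbit of $\alpha_0$.

As $\beta\to\alpha_0$ in $C^0$, the functions $\beta'/\alpha_1'$ converge uniformly. By (E1) on $Y'$, the numbers $c_k(\beta')$ converge to limits $c_k^\infty=O(\sqrt k)$. Fix $k$ with $c^\infty_{k+1}<c^\infty_k+m$. By (E4), we can choose $A$ and $\kappa\in(1,2)$ such that:

- $c^\infty_{k+1}<A<c^\infty_k+m$;
- no sum of actions of $\alpha_0$-orbits and cores lies in $[A,\kappa A]$.

Let $\mathcal X_T$ consist of those $x\in\mathcal X$ with $A<\mathcal A(x)\le T$ that are not homotopic in $Y\setminus L$ to any $d\,l_i+b\,\mu_i$ with $|d|,|b|\le T^2$. The last condition discards $O(T^4)$ orbits. So $\#\mathcal X_T$ still has exponential growth rate at least $h(\alpha_0)-\varepsilon$.

**Lemma 3.1.** *For every large $T$ there are nondegenerate forms $\beta$, arbitrarily $C^0$-close to $\alpha_0$, such that:*

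1. *$\beta=\alpha_1$ near $L$, and $\beta=\alpha_0$ near each $x\in\mathcal X_T$.*
2. *Each $x\in\mathcal X_T$ is the only $\beta$-orbit of action at most $2T$ in its free homotopy class in $Y\setminus L$.*
3. *All orbits of $\beta'$ have action at least $m$, no orbit set of $\beta'$ has action in $[A,\kappa A]$, and $c_{k+1}(\beta')<A<c_k(\beta')+m$.*

*Proof.* Write $\alpha_0=(1+u)\alpha_1$. Since $L$ consists of orbits of both forms, $u$ and $du$ vanish on $L$. Let $\chi$ be a cutoff equal to $0$ near $0$ and to $1$ on $[1,\infty)$. Replace $u$ near $L$ by $\chi(np)u$. Then perturb very slightly, away from small neighbourhoods of $L$ and of the orbits in $\mathcal X_T$, to obtain a nondegenerate form $\beta_n$.

We have $\beta_n/\alpha_0\to1$ in $C^1$, so the Reeb fields converge uniformly. Orbits of bounded action therefore subconverge to $\alpha_0$-orbits. This gives (3) of the lemma for large $n$.

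Also $|d(\beta_n/\alpha_1)|\le C\sqrt p$ near $L$, so $d\theta(R_{\beta_n})$ is bounded there independently of $n$ and $T$. Suppose that orbits $x_n\ne x$ violate (2) of the lemma. If their limit lies in $Y\setminus L$, it is $x$, which contradicts the hyperbolicity of $x$. Otherwise the limit covers some $\gamma_i$. Then $x$ is homotopic to $d\,l_i+b\,\mu_i$ with $d,b=O(T)$, which is excluded. ∎

## 4. Carrying the link through the perturbation

This section follows the scheme of [AM, ADMP]. Fix a compatible complex structure on $\xi$. It determines a cylindrical structure $J_\beta$ for each contact form $\beta$ on $Y$.

Choose small closed isolating neighbourhoods $V_i$ of the $\gamma_i$. We may assume that $\gamma_i$ is the only $\alpha_0$-orbit with action near $T_i$ that meets $V_i$.

**Lemma 4.1.** *There is $\hbar>0$ with the following property. If $\beta_1$ is nondegenerate, equals $\alpha_0$ on $\bigcup V_i$, and is sufficiently $C^\infty$-close to $\alpha_0$, then every nontrivial $J_{\beta_1}$-cylinder with one end at some $\gamma_i$ has area at least $\hbar$.*

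*Proof.* Otherwise there are such cylinders with areas tending to zero, for forms tending to $\alpha_0$. They must leave $\mathbb R\times V_i$, since otherwise both ends would be $\gamma_i$. Translate the domain and target so that $(0,0)$ maps into $\{0\}\times\partial V_i$.

A bubble would have positive area, so the gradients are bounded. A subsequence converges to a cylinder of zero area whose circles have action $T_i$. This is the trivial cylinder over an $\alpha_0$-orbit of action $T_i$ meeting $\partial V_i$, a contradiction. ∎

Fix any $\delta>0$ with
$$e^{6\delta}\le\kappa,\qquad (e^{2\delta}-1)\max T_i<\min(m,\hbar).\tag{4}$$
Let $\alpha$ be a nondegenerate form with $d(\alpha,\alpha_0)<\delta$. Our goal is
$$h(\alpha)\ge e^{-3\delta}\big(h(\alpha_0)-\varepsilon\big).\tag{5}$$
By (D3), inequality (5) then holds for degenerate $\alpha$ too. Since $\varepsilon$ and $\delta$ can be arbitrarily small, Theorem A follows.

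Regard contact forms as hypersurfaces in the symplectization of $(Y,\xi)$, with its tautological form $\lambda$ and $\omega=d\lambda$. Write $\mathbb R\times L$ for the part lying over $L$. Choose $\beta_1$ as in Lemma 4.1, within distance less than $\delta$ of both $\alpha$ and $\alpha_0$, and with all actions at least $m$. Put
$$K=\{e^\sigma\beta_1:|\sigma|\le2\delta\}.$$

**Proposition 4.2.** *On $K$ there is a smooth path $(I_\tau,Z_\tau)$, $\tau\ge0$, such that:*

1. *$I_\tau$ is $\omega$-compatible and independent of $\tau$ near $\partial K$.*
2. *$Z_\tau$ is an embedded $I_\tau$-holomorphic union of annuli. It equals $\mathbb R\times L$ near $\partial K$, and everywhere when $\tau=0$.*
3. *Along some sequence $\tau_j\to\infty$, the $I_{\tau_j}$ stretch the neck along $\alpha$ and converge on both sides of it, and $Z_{\tau_j}$ converges to a building.*

*Proof.* Take compatible structures $I^r$, $r\ge0$, on the whole symplectization, equal to $J_{\beta_1}$ for $|\sigma|\ge\delta$. Choose them so that $I^0=J_{\beta_1}$ and so that they stretch the neck along $\alpha$ as $r\to\infty$.

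Consider a limit of cylinders from $\gamma_i$ to $\gamma_i$, with $r$ bounded or tending to infinity. By Stokes' theorem, at each $\beta_1$-breaking the total action exceeds the action of the trunk orbit by at most $(e^{2\delta}-1)T_i<m$. So there are no other orbits there, and every $\beta_1$-level is a cylinder. By the same estimate its area is less than $\hbar$. Applying Lemma 4.1 to the top and bottom levels shows that there are no $\beta_1$-levels.

For a generic path, the tuples $(r,(u_i))$ of such cylinders, one for each $\gamma_i$, therefore form a 1-manifold that is proper over $r$. Its only point over $r=0$ is the regular solution $\mathbb R\times L$. The component through this point is a ray on which $r\to\infty$. Parametrize it by $\tau$.

At each end of the symplectization the cylinders approach distinct simple orbits. Adjunction and positivity of intersections thus show that they remain embedded and disjoint.

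Since no $\beta_1$-levels appear in limits, the parts of the cylinders in $|\sigma|\ge S$ are graphs over $\mathbb R\times L$ that tend to zero in $C^\infty$ as $S\to\infty$, uniformly in $\tau$. Cut them off in the collars $S\le|\sigma|\le S+1$.

Now reparametrize $\sigma$ to compress $[-S-2,S+2]$ onto $[-2\delta,2\delta]$. Do this while fixing $[-\delta,\delta]$ and keeping the derivative on the collars independent of $S$. The structures remain $\omega$-compatible, and for large $S$ the cut-off surfaces are symplectic. Modify the structures near the collars to make these surfaces holomorphic, with $C^\infty$ bounds uniform in $\tau$. Compactness gives the last assertion. ∎

Let $Z^+$ and $Z^-$ be the levels of this building in the cobordisms above and below $\alpha$. Let $L'$ be the link of $\alpha$-orbits underlying the negative ends of $Z^+$. **These objects do not depend on $T$.** We do not claim that $L'$ is isotopic to $L$.

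## 5. Carrying a long orbit

This section takes place in $Y'$. Fix $T$, a form $\beta$ from Lemma 3.1, and $x\in\mathcal X_T$.

Let $N=\{p\le\eta\}\subset Y'$, where $\eta>0$ is so small that $\beta'=\alpha_1'$ on $N$ and $x$ avoids $N$. Put $M=Y'\setminus\operatorname{int}N\subset Y\setminus L$. Fix any cylindrical structure $J_0$ for $\beta'$.

Call an almost complex structure *split* if it preserves the planes $\langle\partial_s,R\rangle$ and the contact planes, and induces their orientations. Let $\mathcal J$ be the set of structures $J$ on $\mathbb R\times Y'$ such that:

- $J=J_0$ outside a compact set, and $J$ is split on $\mathbb R\times N$;
- $J$ is compatible with $d\lambda_J$ for some 1-form $\lambda_J$ that equals $\phi(s)\beta'$ near the ends, with $\phi,\phi'>0$.

Paths in $\mathcal J$ are piecewise smooth, have a common compact set, and come with a path of forms $\lambda_J$.

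Call $J$ *thin* if one can take $\phi(+\infty)\le\kappa\,\phi(-\infty)$. In that case a curve from $a$ to $b$ satisfies $\mathcal A(b)\le\kappa\mathcal A(a)$.

**Proposition 5.1.** *Let $J_\tau$, $\tau\in[0,1]$, be a path of thin structures starting at $J_0$. Then $\mathbb R\times M$ contains a $J_1$-holomorphic punctured sphere with the following ends: a single positive end, at $x$; one negative end at $x$; and possibly other negative ends, all contractible in $M$.*

### Short curves

Let $\mathcal O$ be the finite set of orbit sets of $\beta'$ in class $\Gamma$ with action less than $A$. None of them contains $x$.

Write $a\to_Jb$ if there is a broken $J$-curve from $a$ to $b$, with symplectization levels allowed. Call $J$ *confined* if $a\in\mathcal O$ and $a\to_Jb$ imply $b\in\mathcal O$.

By (3), $x$ bounds a rational 2-chain. Intersecting with this chain defines a function $\operatorname{lk}:\mathcal O\to\mathbb Q$ such that
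$$(\mathbb R\times x)\bullet C=\operatorname{lk}(a)-\operatorname{lk}(b)\tag{6}$$
for every surface $C$ from $a$ to $b$. For $b\in\mathcal O$ define
$$g_J(b)=\min\{\operatorname{lk}(a):a\in\mathcal O,\ a\to_Jb\},\qquad\min\emptyset=+\infty .$$
**Only finitely many functions $g_J$ are possible.**

**Lemma 5.2.** *Let $J$ be confined and connected to $J_0$ in $\mathcal J$. Let $D$ be a broken $J_0$-curve with no negative ends that contains a plane. Then there is $b\in\mathcal O$ with $g_J(b)<\infty$ and $D\bullet(\mathbb R\times b)>0$.*

*Proof.* Choose $z$ in the projection of the plane to $Y'$. Suppose first that the data are generic.

Represent $\sigma_{k+1}$ by a cycle $\zeta$ of action less than $A$. After reparametrizing $s$ near the ends, (E3) gives a chain map $\Phi$ for $J$. The cycle $U\Phi\zeta$ represents $\sigma_k$, so it contains a generator $c$ with $\mathcal A(c)\ge c_k(\beta')$. Hence there are $a\in\mathcal O$ and $b$ with $a\to_Jb$, together with a $J_0$-curve from $b$ to $c$ through $(0,z)$. By approximation and compactness the same holds for arbitrary data, with the last curve possibly broken.

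Confinement gives $b\in\mathcal O$. So the last curve has area less than $A-c_k(\beta')<m$. The simple curve underlying the plane has no negative ends, so it has area at least $m$. It therefore differs from the component through $(0,z)$. Apply Lemma 2.1. ∎

### Long curves

Let $B$ be a surface from $x$ to $x$. Then $B-\mathbb R\times x$ is a class in $H_2(Y')$. Let $e(B)$ be its intersection number with $\Gamma$, with the sign for which
$$B\bullet C=\operatorname{lk}(a)-\operatorname{lk}(b)+e(B)\tag{7}$$
whenever $C$ goes from $a$ to $b$ in $\mathcal O$.

An *$x$-building* for $J$ is a connected genus zero holomorphic building $B$ such that:

- it has exactly one positive end and one negative end, both at $x$;
- all its levels lie in $\mathbb R\times M$;
- $e(B)\le0$.

Its trunk orbits are homotopic to $x$ in $M$. By Lemma 3.1, those of action at most $2T$ equal $x$. In particular there are no levels above the $J$-level, and the $J$-level is a single curve.

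Call $B$ *clean* if it is an unbroken cylinder with $e(B)=0$. Call $J$ *good* if it is confined and all its $x$-buildings are clean.

By compactness, failure to be good is preserved under $C^\infty$ limits with a common compact set. The structure $J_0$ is good, and its only $x$-building is $\mathbb R\times x$. Let $\mathcal G$ be the set of structures joined to $J_0$ by a path of good structures.

**Lemma 5.3.** *Every $J\in\mathcal G$ has a clean $x$-building.*

*Proof.* We first show that a $J$-cylinder $u$ from $x$ to $x$ that avoids the cylinders over the cores lies in $\mathbb R\times M$.

Choose $\Psi(p)$ with $\Psi=0$ for $p\ge\eta$ and $\Psi'>0$ for $p<\eta$. Away from the cores,
$$d\big(\Psi(p)(d\theta+\sqrt2\,dt)\big)=\Psi'(p)\,d\beta'.$$
This form has integral zero on $u$, by Stokes' theorem. It is nonnegative on $u$, because $J$ is split on $\mathbb R\times N$. So $u$ is tangent to $\langle\partial_s,R\rangle$ wherever $p<\eta$, and $p\circ u$ is locally constant there. By connectedness, $u$ never enters $\{p<\eta\}$.

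Thus lying in $\mathbb R\times M$ is an open and closed condition on cylinders from $x$ to $x$.

Along a path of good structures the space of clean cylinders is compact. These cylinders are embedded near their ends, which lie in $\mathbb R\times\operatorname{int}M$. A small compactly supported perturbation of the path in that region keeps it good and makes the space a compact 1-manifold. Over $J_0$ there is exactly one point, and it is regular. So there is a point over the other endpoint. Let the perturbation tend to zero. ∎

### Stacking

For $J^*\in\mathcal G$ and large $R$, let $J_\tau\#_RJ^*$ equal $J^*$ on $\{s\le R/2\}$ and the translate of $J_\tau$ by $R$ on $\{s\ge R/2\}$.

This structure belongs to $\mathcal J$. To see this, multiply $\lambda_{J_\tau}$ by a large constant independent of $R$, and interpolate in the neck. This also gives action bounds independent of $R$. Note that $J_0\#_RJ^*=J^*$.

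**Lemma 5.4.** *For all sufficiently large $R$ and all $\tau\in[0,1]$, the structure $J=J_\tau\#_RJ^*$ has the following properties.*

1. *It is confined.*
2. *If it has an $x$-building, then $g_J\ge g_{J^*}$.*
3. *If it has an $x$-building that is not clean, then $g_J\ne g_{J^*}$.*

*Proof.* It suffices to prove each claim along a subsequence of any sequence $J^n=J_{\tau_n}\#_{R_n}J^*$ with $R_n\to\infty$ and $\tau_n\to\tau$. We pass to subsequences freely. In particular we assume that $g_{J^n}=g$ is constant.

*Step 1: short curves.* Let $C_n$ be $J^n$-curves from $a_1\in\mathcal O$ to $b_1$. In their limit, let $a'$ be the positive end of the $J^*$-level. Then
$$a_1\to_{J_\tau}a'\to_{J^*}b_1 .$$
Thinness gives $\mathcal A(a')<\kappa A$, so $a'\in\mathcal O$ by the action gap in Lemma 3.1. Since $J^*$ is confined, $b_1\in\mathcal O$. Symplectization levels do not increase action, so the first claim follows.

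*Step 2: the long curve.* Let $B_n$ be $x$-buildings for $J^n$, with $J^n$-levels $v_n$, and pass to a limit.

The trunk leaves the $J_\tau$-level at an orbit of action at most $\kappa T$. This orbit must be $x$, and the trunk is then trivial in the neck. Let $B^*$ be the part of the limit that descends from this copy of $x$.

At heights $s_n$ tending slowly to infinity, the trunk of $v_n$ contains a circle close to $\{s_n\}\times x$. Cut $B_n$ along this circle. The lower part converges to $B^*$.

The upper part consists of a piece $v_n'$ of $v_n$, together with a broken $J_0$-curve $D_n$ that caps the negative punctures of $v_n'$. The curve $D_n$ has no negative ends. It is either empty or contains a plane. We may assume that its relative homology class is constant, and we write $D$ for one such curve.

Attach $(-\infty,s_n]\times x$ to the boundary of $v_n'$, after a small homotopy, and call the result $\hat v_n$. Put $e'=e(\hat v_n\cup D_n)$. For large $n$ this is constant, and
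$$e'+e(B^*)=e(B_n)\le0 .$$
If $e(B^*)>0$, then $e'<0$. Otherwise $B^*$ is an $x$-building for the good structure $J^*$, so it is clean and $e'=e(B_n)$. In either case,
$$e'\le0,\qquad\text{and }e'=0\text{ implies that }B^*\text{ is clean.}\tag{8}$$

*Step 3: the inequality.* Let $g(b)<\infty$. Choose broken $J^n$-curves from $a\in\mathcal O$ to $b$ with $\operatorname{lk}(a)=g(b)$. Let $C_n$ be their $J^n$-levels, going from $a_1$ to $b_1$, and take $a'$ as in Step 1. Positivity and (6) give $\operatorname{lk}(a)\ge\operatorname{lk}(a_1)$. Since $a'\to_{J^*}b$, we also have $\operatorname{lk}(a')\ge g_{J^*}(b)$.

Choose $s_n$ so that the slice of $C_n$ at height $s_n$ is close to $a'$. Then the attached half-cylinder has intersection number $\operatorname{lk}(a')-\operatorname{lk}(b_1)$ with $C_n$.

The curve $v_n$ is not a component of $C_n$, because $\mathcal A(x)>A$. So all other terms of (2) are nonnegative, and
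$$\hat v_n\bullet C_n\ge\operatorname{lk}(a')-\operatorname{lk}(b_1).$$
On the other hand, (7) gives
$$\hat v_n\bullet C_n+D\bullet(\mathbb R\times b_1)=\operatorname{lk}(a_1)-\operatorname{lk}(b_1)+e'.$$
Subtracting and using Lemma 2.1, we obtain
$$g(b)\ \ge\ g_{J^*}(b)-e'+D\bullet(\mathbb R\times b).\tag{9}$$

*Step 4: conclusion.* Both $-e'$ and $D\bullet(\mathbb R\times b)$ are nonnegative. This proves the second claim.

Suppose that $g=g_{J^*}$. This function is finite somewhere, by (E3) applied to $\sigma_{k+1}$. So (9) forces $e'=0$, and $B^*$ is clean by (8). If $D$ were nonempty, Lemma 5.2 for $J^*$ would make $g(b)>g_{J^*}(b)$ for some $b$. Hence $D$ is empty, and $B_n$ is clean for large $n$. This proves the third claim. ∎

*Proof of Proposition 5.1.* Choose $J^*\in\mathcal G$ so that $g_{J^*}$ is maximal in the pointwise order. This is possible because there are only finitely many such functions. Fix a large $R$, and put $P_\tau=J_\tau\#_RJ^*$. We claim that every $P_\tau$ is good.

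Otherwise there is a first parameter $\tau_0>0$ at which $P_{\tau_0}$ is not good. For $\tau<\tau_0$ we have $P_\tau\in\mathcal G$. Lemmas 5.3 and 5.4 give $g_{P_\tau}\ge g_{J^*}$, and maximality gives equality. Broken curves persist in limits, so
$$g_{P_{\tau_0}}\le g_{J^*}.$$
But $P_{\tau_0}$ is confined and not good, so it has an $x$-building that is not clean. By Lemma 5.4, $g_{P_{\tau_0}}\ge g_{J^*}$ and $g_{P_{\tau_0}}\ne g_{J^*}$. This is a contradiction.

Thus $J_1\#_RJ^*$ has a clean cylinder for every large $R$. Let $R\to\infty$. As in Step 2, the top level of the limit is a $J_1$-curve whose trunk end is $x$. Its other negative ends bound sub-buildings that project to discs in $M$. ∎

## 6. Proof of Theorem A

Fix a large $T$ and a form $\beta$ from Lemma 3.1 with $d(\beta,\beta_1)<\delta$. Then $K$ lies in
$$W=\{e^\sigma\beta:|\sigma|<3\delta\}.$$
Identify $W$ with $\mathbb R\times Y$ so that $\lambda=\phi(s)\beta$, where $\phi$ increases from $e^{-3\delta}$ to $e^{3\delta}$.

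Extend $Z_\tau$ by $\mathbb R\times L$. Extend $I_\tau$ compatibly and independently of $\tau$, so that $Z_\tau$ is holomorphic and $I_\tau=J_\beta$ near the ends. Prepend a path from $J_\beta$ to $I_0$, for $\tau\in[-1,0]$, along which $\mathbb R\times L$ stays holomorphic.

Say that a curve $v$ *represents $x$* if:

- it is a punctured sphere with a single positive end, at $x$;
- $v\bullet Z_\tau=0$, so that $v$ avoids $Z_\tau$;
- the loops around all its negative punctures except one, the *main* puncture, are contractible in $W\setminus Z_\tau$.

The inclusion of the upper end identifies $W\setminus Z_\tau$ with $Y\setminus L$ up to homotopy. Every circle in $v$ that separates the positive puncture from the main puncture is then homotopic to $x$.

**Lemma 6.1.** *Suppose that curves representing $x\in\mathcal X_T$ converge to a building whose top level $u$ is a nontrivial $J_\beta$-curve. Then $u\bullet(\mathbb R\times L)>T^2/2$.*

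*Proof.* The trunk end of $u$ has action less than $\mathcal A(x)$, and a loop near this end is homotopic to $x$ in $Y\setminus L$. By Lemma 3.1, the end must cover some $\gamma_i$, with multiplicity $d\le T/m$. The loop has class $d\,l_i+b\,\mu_i$, and $|b|>T^2$ by the definition of $\mathcal X_T$. By (2), the pairing is at least $|b+\sqrt2\,d|>T^2/2$. ∎

**Lemma 6.2.** *For every $j$ and every $x\in\mathcal X_T$, some $I_{\tau_j}$-curve represents $x$.*

*Proof.* For $\tau\in[-1,\tau_j]$, the $Z_\tau$ form a compactly supported isotopy of symplectic cylinders, and their areas are constant by Stokes' theorem. Moser's argument and the symplectic neighbourhood theorem give a compactly supported isotopy $\psi_\tau$, starting at the identity, such that $\psi_\tau(\mathbb R\times L)=Z_\tau$ and $\psi_\tau^*\omega=\omega$ near $\mathbb R\times L$.

The structure $\psi_\tau^*I_\tau$ is split along $\mathbb R\times L$, because it preserves the tangent planes and their symplectic complements. For small $\eta$, deform it within $\{p\le2\eta\}$ to a $\psi_\tau^*\omega$-compatible structure $J_{\tau,\eta}$ that is split on $\{p\le\eta\}$. Explicitly, cut off the off-diagonal blocks of its metric and take the associated compatible structure.

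This changes nothing where the structure was already split. The change is $O(\sqrt\eta)$ in $C^0$ and bounded in $C^1$.

Now transplant to $Y'$. Keep $J_{\tau,\eta}$ outside $\{p<\eta/2\}$, and extend it by split structures over the new solid tori. Arrange that the result equals a fixed cylindrical structure outside a compact set, and everywhere when $\tau=-1$.

Near $\mathbb R\times L$, the form $\psi_\tau^*\lambda-\lambda$ is closed and vanishes near the ends. It therefore equals $dF_\tau$, with $F_\tau$ locally constant near the ends. Extend $F_\tau$ from $\{p\ge\eta/2\}$ over the new solid tori, keeping this property, and use $\phi\beta'+dF_\tau$ there. By (4), we have obtained a path of thin structures.

Proposition 5.1 gives a curve in $\mathbb R\times M$. Its image under $\psi_{\tau_j}$ represents $x$, for an almost complex structure that tends to $I_{\tau_j}$ as $\eta\to0$.

Pass to a limit building. Each level pairs nonnegatively with the corresponding level of $Z_{\tau_j}$, since the components of $Z_{\tau_j}$ have self-pairing zero. The total pairing is zero, so each level has pairing zero. By Lemma 6.1 there are no upper symplectization levels. The $I_{\tau_j}$-level then represents $x$. ∎

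### Stretching the neck

Let $j\to\infty$ along a subsequence on which these curves converge, jointly with $Z_{\tau_j}$, for all $x\in\mathcal X_T$. Below, constants in $O(\cdot)$ may depend on $\alpha$ and $Z^\pm$, but not on $T$ or $\beta$.

The total pairing of the two limit buildings is zero. A negative contribution can come only from a component that covers a component of $Z^+$ or $Z^-$. The total degree of such covers is $O(T)$, by the action bound. Since $Z^\pm$ are fixed, these contributions sum to at least $-O(T)$. Hence every other contribution is $O(T)$.

For large $T$, Lemma 6.1 now excludes upper symplectization levels. So the level in the cobordism above $\alpha$ is a single curve $v_x$ with positive end $x$, and
$$v_x\bullet Z^+=O(T).\tag{10}$$
Its trunk end is an $\alpha$-orbit $x'$ with $\mathcal A(x')\le e^{3\delta}T$.

Let $\ell_x$ be the loop cut out by this end on a slice $\{-S\}\times Y$, with $S$ large. We use the following observation.

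> **(∗)** If $\ell_x$ and $\ell_y$ are freely homotopic in the complement of $Z^+$, then $x=y$.

Indeed, a homotopy has compact image, so it also avoids $Z_{\tau_j}$ for large $j$. In $W\setminus Z_{\tau_j}$ the two loops are homotopic to $x$ and $y$. So $x$ and $y$ are homotopic in $Y\setminus L$, and (D1) gives $x=y$.

### Counting

*Orbits with $x'\not\subset L'$.* A free homotopy from $x'$ to $y'$ in $Y\setminus L'$ avoids the slice of $Z^+$ when $S$ is large. By (∗), there are at most $n_{L'}(e^{3\delta}T)$ such $x$.

*Orbits with $x'\subset L'$.* Write $x'=\gamma^d$ with $\gamma$ simple. There are $O(T)$ choices of $(\gamma,d)$. Fix one of them.

Let $z_1,\dots,z_n$ be the branches of $Z^+$ at $\gamma$, and choose one branch $z_x$ of the trunk end of $v_x$. By (1),
$$z_x-z_i=e^{\nu_i(x)s}\big(f_{i,x}(t)+o(1)\big).$$
By (2) and (10), the mean winding of $f_{i,x}$ is within $O(T)$ of $\rho_\gamma$. It lies in $\frac1{d\,n!}\mathbb Z$. Hence each $\nu_i(x)$ has $O(T^2)$ possible values.

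For each $i$, record $\nu_i(x)$ and a closed quadrant of $\mathbb C$ containing $f_{i,x}(0)$. We claim that this record determines $x$.

Suppose that $x$ and $y$ have the same record. For $r\in[0,1]$, the function $(1-r)f_{i,x}+rf_{i,y}$ solves a linear ODE and is nonzero at $0$. So it is nowhere zero. For large $S$, the loops
$$t\mapsto(1-r)z_x(-S,t)+rz_y(-S,t),\qquad t\in\mathbb R/d\mathbb Z,$$
therefore avoid all the branches $z_i$. By (∗), $x=y$.

Since $n$ is bounded independently of $T$, the number of records is polynomial in $T$. Altogether,
$$\#\mathcal X_T\le n_{L'}(e^{3\delta}T)+T^{O(1)} .$$
Taking exponential growth rates and applying (D2) gives $h(\alpha_0)-\varepsilon\le e^{3\delta}h(\alpha)$. This is (5), and Theorem A is proved. ∎

## References

[ADMM] M. Alves, L. Dahinden, M. Meiwes, L. Merlin, *C⁰-robustness of topological entropy for geodesic flows*, arXiv:2109.03917.

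[ADMP] M. Alves, L. Dahinden, M. Meiwes, A. Pirnapasov, *C⁰-stability of topological entropy for Reeb flows in dimension 3*, arXiv:2311.12001.

[AM] M. Alves, M. Meiwes, *Braid stability and the Hofer metric*, Ann. H. Lebesgue 7 (2024).

[AM2] M. Alves, M. Meiwes, *Polytopes and C⁰-Riemannian metrics with positive h_top*, arXiv:2602.08521.

[AMa] M. Alves, M. Mazzucchelli, *From curve shortening to flat link stability and Birkhoff sections of geodesic flows*, arXiv:2408.11938.

[AMS] M. Alves, M. Meiwes, B. Sohn, *Robustness of topological entropy under small area deformations*, arXiv:2608.31132.

[AP] M. Alves, A. Pirnapasov, *Reeb orbits that force topological entropy*, Ergodic Theory Dynam. Systems 42 (2022).

[BEHWZ] F. Bourgeois, Y. Eliashberg, H. Hofer, K. Wysocki, E. Zehnder, *Compactness results in symplectic field theory*, Geom. Topol. 7 (2003).

[CDR] V. Colin, P. Dehornoy, A. Rechtman, *On the existence of supporting broken book decompositions for contact forms in dimension 3*, Invent. Math. 231 (2023).

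[CH] D. Cristofaro-Gardiner, M. Hutchings, *From one Reeb orbit to two*, J. Differential Geom. 102 (2016).

[CHP] D. Cristofaro-Gardiner, M. Hutchings, D. Pomerleano, *Torsion contact forms in three dimensions have two or infinitely many Reeb orbits*, Geom. Topol. 23 (2019).

[CHR] D. Cristofaro-Gardiner, M. Hutchings, V. Ramos, *The asymptotics of ECH capacities*, Invent. Math. 199 (2015).

[H1] M. Hutchings, *Lecture notes on embedded contact homology*, in Contact and Symplectic Topology, Springer, 2014.

[H2] M. Hutchings, *An elementary alternative to ECH capacities*, arXiv:2201.03143.

[H3] M. Hutchings, *Braid stability for periodic orbits of area-preserving surface diffeomorphisms*, arXiv:2303.07133.

[HT] M. Hutchings, C. Taubes, *Proof of the Arnold chord conjecture in three dimensions II*, Geom. Topol. 17 (2013).

[HWZ] H. Hofer, K. Wysocki, E. Zehnder, *Properties of pseudoholomorphic curves in symplectisations II*, Geom. Funct. Anal. 5 (1995).

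[I] K. Irie, *Dense existence of periodic Reeb orbits and ECH spectral invariants*, J. Mod. Dyn. 9 (2015).

[IS] S. Ivashkovich, V. Shevchishin, *Gromov compactness theorem for J-complex curves with boundary*, Int. Math. Res. Not. (2000).

[M] M. Meiwes, *Topological entropy and orbit growth in link complements*, arXiv:2308.06047.

[N] S. Newhouse, *Continuity properties of entropy*, Ann. of Math. 129 (1989).

[S] R. Siefring, *Relative asymptotic behavior of pseudoholomorphic half-cylinders*, Comm. Pure Appl. Math. 61 (2008).

[T] C. Taubes, *Embedded contact homology and Seiberg–Witten Floer cohomology I–V*, Geom. Topol. 14 (2010).

[Y] Y. Yomdin, *Volume growth and entropy*, Israel J. Math. 57 (1987).
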